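\documentclass[pdftex,twocolumn,epjc3]{svjour3}
\RequirePackage{amsmath}
\RequirePackage{amssymb}
\RequirePackage[numbers,sort&compress]{natbib}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Prob}{\mathrm{Prob}}
\begin{document}

\title{Resistor-network bounds on the phase boundary near a magnetic percolation transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Simulations of diluted XY and Heisenberg magnets indicate that the ordering temperature $T_c$ vanishes at the percolation threshold with an exponent $\phi$ that is set by the random resistor network and does not depend on the spin symmetry. We study this connection analytically for the three-dimensional site-diluted $n$-vector model. For every $n\ge2$, every dilution and every block size $L$, we prove $cJ/(R_+\ln 2L)\le T_c\le CJ/R_-$. Here $R_\pm$ are resistances of finite blocks of the diluted lattice, and the constants depend only on $n$. The logarithm is absent for $n=2$ and $n=4$. If both resistances obey single-parameter scaling, an assumption about percolation alone that we do not prove, it follows that $\phi=\nu_p\tilde\zeta_R$ for all $n\ge2$, including the Heisenberg case. The proof combines a two-replica inequality with an induction over length scales and needs no reflection positivity. The bounds also hold for the unfrustrated model of the hexagonal ferrites.
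\end{abstract}

\section{Introduction}
\label{sec:intro}

Nonmagnetic impurities weaken a magnet by thinning out its network of exchange bonds. Order disappears when their concentration $p$ reaches the percolation threshold $p_c$. For spins with a continuous symmetry, the ordering temperature is expected to vanish as $T_c\sim|p-p_c|^\phi$. Scaling and renormalization group arguments \cite{Shender,Coniglio,HL,HA} express $\phi$ through the exponents of the random resistor network.

This prediction received new attention when an exponent close to $2/3$ was measured in PbFe$_{12-x}$Ga$_x$O$_{19}$ \cite{Rowley}. Khairnar, Lerch and Vojta \cite{KLV} tested it by Monte Carlo simulation. They found $\phi=1.09(2)$ and $1.08(2)$ for cubic XY and Heisenberg models and $1.12(3)$ for a hexaferrite model, and they proposed that $\phi$ is super-universal, i.e., independent of both lattice and spin symmetry. The experimental curve was later reproduced by allowing the Ga ions to prefer one sublattice \cite{Sowadski}.

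The link between $T_c$ and the resistor network is not obvious. It treats the spins as harmonic, whereas vortices and spin-wave interactions can be decisive. In two dimensions, for example, the XY model has a low-temperature phase while the Heisenberg model has none \cite{DHY,Li}. Published rigorous results do not settle the matter. The infrared bound \cite{FSS} needs reflection-symmetric couplings. Dario and Garban \cite{DG} proved that the diluted XY model has $T_c>0$ for all $p<p_c$, and Pei \cite{Pei} proved that the planar XY phase boundary is locally Lipschitz. Neither work determines how $T_c$ vanishes. Both use the monotonicity of correlations in the couplings \cite{Ginibre}, which is not known for Heisenberg spins.

Here we prove the link in three dimensions, in the form of inequalities that hold at all dilutions. We have two aims. The first is to enclose $T_c$ between two inverse resistances of finite blocks, for any number $n\ge2$ of spin components. This result, Eq.~(\ref{eq:main}), is unconditional. The second is to deduce the value and the super-universality of $\phi$. That step needs a scaling assumption, but one that concerns only resistors.

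Sections \ref{sec:model} and \ref{sec:perc} define the models and the resistances. Section \ref{sec:method} develops the tools. The bounds and the exponent are derived in Sec.~\ref{sec:results}, and Sec.~\ref{sec:concl} discusses what remains open.

\section{The Models}
\label{sec:model}

\subsection{Site-diluted $n$-vector model on the cubic lattice}

We place $n$-component unit vectors $\bS_u$ on a periodic cubic lattice of $N=\Lambda^3$ sites, with energy
\begin{equation}
-J\sum_{\langle uv\rangle}\epsilon_u\epsilon_v\,\bS_u\cdot\bS_v .
\end{equation}
The independent variables $\epsilon_u$ equal 0 with probability $p$ and 1 otherwise. We write $K=J/T$ and $\mathbf m=N^{-1}\sum_u\epsilon_u\bS_u$. Thermal and disorder averages are $\langle\dots\rangle$ and $[\dots]$.

The system is \emph{ordered} if $[\langle|\mathbf m|^2\rangle]$ stays bounded away from zero as $N\to\infty$. It is \emph{paramagnetic} if $[\langle\bS_u\cdot\bS_v\rangle]$ decays exponentially, uniformly in $N$. A lower bound on $T_c$ will mean order at all lower temperatures. An upper bound will mean paramagnetism at all higher ones. We therefore need not assume that the transition is sharp. The letters $c$ and $C$ denote positive constants that depend at most on $n$ and may change from line to line.

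We use two standard facts. For all $n$, $\langle\bS_u\cdot\bS_v\rangle\ge0$. For Ising and XY ferromagnets on any graph, this correlation increases with every coupling \cite{Ginibre}.

We also use an embedding of XY models, see, e.g., Ref.~\cite{AGS}. Let $P$ be a coordinate plane in spin space, and write the projection of $\bS_u$ on $P$ as $r_ue^{\ii\theta_u}$. If the other $n-2$ components are frozen, the angles $\theta_u$ form an XY model with couplings $Kr_ur_v$ on the occupied bonds.

\subsection{Hexaferrite model}

The hexaferrite model of Ref.~\cite{KLV} has 24 sites per double unit cell. Its leading exchange interactions are unfrustrated. Reversing the spins on the minority sublattices turns it into a periodic short-range ferromagnet. We return to it in Sec.~\ref{sec:hexa}.

\section{Predictions of Percolation Theory}
\label{sec:perc}

Replace each bond between occupied sites by a unit resistor. For a network $H$, let $\cE_H(f)=\sum_{\langle uv\rangle\in H}(f_u-f_v)^2$. Sources $g_u$ that sum to zero on each cluster of $H$ drive currents $I_{uv}$ and dissipate the power
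\begin{equation}
\cW_H(g)=\sum_{\langle uv\rangle}I_{uv}^2=\max_f\frac{(\sum_u g_uf_u)^2}{\cE_H(f)} .
\label{eq:power}
\end{equation}
A unit source and a unit sink give the two-point resistance. Its maximum over pairs of sites is the \emph{resistance diameter} of $H$.

Divide the lattice into blocks $B$ of side $L$, and let $B^+$ be the concentric cube of side $3L$. We attach two resistances to each block.

The \emph{shell resistance} $R_B$ is the resistance between $B$ and the outermost layer of $B^+$, each treated as a single terminal.

The \emph{internal resistance} $D_B$ is defined as follows. A path \emph{spans} a block if it consists of occupied sites of that block and joins two opposite faces. Suppose that $B$ is spanned, and that all paths spanning $B$ or one of its six neighbors belong to one cluster $\cC_B$ of $B^+$. Assemble $\cC_B$ by inserting its bonds one at a time, and record the largest resistance diameter of any cluster formed on the way. Then $D_B$ is the minimum of this number over all orders of insertion. If the supposition fails, $D_B=\infty$. If two adjacent blocks have finite $D_B$, their clusters share a site. A finite $D_B$ never exceeds $27L^3$.

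Let $\eta$ be a small numerical constant, fixed below. We define the quantiles
\begin{align}
R_-(L)&=\sup\{R:\ \Prob(R_B<R)\le\eta\},\\
R_+(L)&=\inf\{R\ge1:\ \Prob(D_B>R)\le\eta\}.
\end{align}
They depend on $p$ but not on the spins.

In the scaling theory of percolation, the only relevant length is $\xi_p\sim|p-p_c|^{-\nu_p}$, and resistances on that scale are of order $\xi_p^{\tilde\zeta_R}$. Blocks whose side is a large multiple of $\xi_p$ are well connected to their neighbors. We express this picture as follows.

\smallskip
\noindent\emph{Resistance scaling.} As $p\to p_c$ from below, there are block sizes $L$ and $L'$, bounded by a power of $\xi_p$, such that
\begin{equation}
R_+(L)\le\xi_p^{\tilde\zeta_R+o(1)},\qquad R_-(L')\ge\xi_p^{\tilde\zeta_R-o(1)} .
\label{eq:scaling}
\end{equation}

The maximum in the definition of $D_B$ runs over at most $CL^9$ choices of a stage and a pair of sites. By Markov's inequality, it costs only a factor $L^{o(1)}$ if all moments of the two-point resistance in a partly filled cube scale with the single exponent $\tilde\zeta_R$. Field theory predicts such scaling for bulk clusters \cite{JS}. We use (\ref{eq:scaling}) only in Secs.~\ref{sec:exponent} and \ref{sec:hexa}.

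\section{Analytical Methods}
\label{sec:method}

\subsection{A two-replica inequality}

Consider an XY model on any finite graph, with weight $\exp\sum K_{uv}\cos(\theta_u-\theta_v)$ and $K_{uv}\ge0$. Each bond has a fixed orientation. For a nonempty set $A$ of sites, let $Z(\theta_A)$ be the partition function with the angles in $A$ fixed, and let $Z$ be its uniform average over $\theta_A$. Expanding the weight in powers of $e^{\pm\ii\theta_u}$ shows that $Z(\theta_A)\le Z(0)$. Put $\pi_A=Z(0)/Z$, and let $m_u$ be the mean of $\cos\theta_u$ when $\theta_A=0$.

We claim that the \emph{unpinned} model satisfies
\begin{multline}
\Big\langle\exp\sum_{\langle uv\rangle}K_{uv}\lambda_{uv}(m_v\sin\theta_u-m_u\sin\theta_v)\Big\rangle\\
\le\pi_A\exp\Big(2\sum_{\langle uv\rangle}K_{uv}\lambda_{uv}^2\Big)
\label{eq:GD}
\end{multline}
for all real $\lambda_{uv}$. This will play the role of Gaussian domination \cite{FSS}.

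Following Ginibre \cite{Ginibre}, write two replicas as $\theta=a+b$ and $\theta'=a-b$, with $a$ and $b$ independent and uniform on the circle. Let $y_u=e^{\ii a_u}\cos b_u$ and $z_u=e^{\ii a_u}\sin b_u$. We twist these two fields in opposite directions:
\begin{align}
\Phi_\alpha&=2\sum K_{uv}\,\mathrm{Re}\big(e^{-\ii\alpha_{uv}}y_u\bar y_v+e^{\ii\alpha_{uv}}z_u\bar z_v\big)\nonumber\\
&=\sum K_{uv}\big(e_{uv}\cos\alpha_{uv}+j_{uv}\sin\alpha_{uv}\big),
\label{eq:Phi}
\end{align}
where
\begin{align*}
e_{uv}&=\cos(\theta_u-\theta_v)+\cos(\theta'_u-\theta'_v),\\
j_{uv}&=\sin(\theta_u-\theta'_v)+\sin(\theta'_u-\theta_v).
\end{align*}
At $\alpha=0$, the replicas are independent.

Fix both replicas on $A$, expand $e^{\Phi_\alpha}$ in monomials of $y,\bar y,z,\bar z$, and integrate over the other sites. Every single-site integral is nonnegative, because it either vanishes or is an average of even powers of $\cos b$ and $\sin b$. The twist only contributes phases. Taking absolute values term by term therefore sets $\alpha=0$ and replaces $y_u,z_u$ on $A$ by their moduli. This corresponds to $a_u=0$ and some $\tilde b_u\in[0,\pi/2]$. The integral is thus at most $Z(\tilde b)Z(-\tilde b)\le Z(0)^2$.

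Now set $\theta'_A=0$ and average over $\theta_A$. We obtain
\begin{equation}
\langle\langle e^{\Phi_\alpha-\Phi_0}\rangle\rangle\le\pi_A ,
\end{equation}
with the first replica free and the second pinned. On bonds with $|\lambda_{uv}|\le1$, choose $\alpha_{uv}=\arcsin\lambda_{uv}$ and use $1-\cos\alpha_{uv}\le\lambda_{uv}^2$. On the others, choose $\alpha_{uv}=0$ and use $\lambda_{uv}j_{uv}\le2\lambda_{uv}^2$. In both cases,
\[
\Phi_\alpha-\Phi_0\ge\sum K_{uv}(\lambda_{uv}j_{uv}-2\lambda_{uv}^2).
\]
Jensen's inequality for the second replica replaces $j_{uv}$ by its mean, $m_v\sin\theta_u-m_u\sin\theta_v$. This proves (\ref{eq:GD}).

To apply it, let $H$ be a subnetwork with $K_{uv}\ge\kappa$ on its bonds and $m_u\ge m_*>0$ on its sites. For sources $g$ on $H$, define
\begin{equation}
V(g)=\sum_u g_u e^{\ii\theta_u}/m_u .
\end{equation}
Choose $K_{uv}\lambda_{uv}m_um_v=I_{uv}$ on $H$, and $\lambda_{uv}=0$ elsewhere. By current conservation, (\ref{eq:GD}) becomes
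\begin{equation}
\big\langle e^{\mathrm{Im}V(g)}\big\rangle\le\pi_A\exp\frac{2\cW_H(g)}{\kappa m_*^4} .
\label{eq:GD2}
\end{equation}
Rotation invariance gives the same bound for $\mathrm{Re}\,V$.

\subsection{Networks of low resistance}
\label{sec:low}

\paragraph{Order for $n=2$.}
Let $H$ be connected, with resistance diameter $R$ and couplings at least $\kappa\ge100R$. We show that, whatever the ferromagnetic couplings outside $H$,
\begin{equation}
\langle\bS_u\cdot\bS_v\rangle\ge1/\sqrt2\qquad\text{for all }u,v\in H.
\label{eq:order}
\end{equation}

Take $A=\{o\}$ with $o\in H$. Then $\pi_A=1$ and $m_u=\langle\bS_o\cdot\bS_u\rangle>0$. Let $u$ be a site where $m_u$ takes its minimum $m_*$ on $H$. Put a unit source at $u$ and a unit sink at $o$, so that $\langle|V|^2\rangle=m_*^{-2}-1$. Expanding (\ref{eq:GD2}) to second order in the source strength gives $\langle|V|^2\rangle\le8R/(\kappa m_*^4)$. Hence
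\begin{equation}
m_*^2(1-m_*^2)\le8R/\kappa<1/4 ,
\label{eq:gap}
\end{equation}
which excludes $m_*^2=1/2$.

The value $1/2$ remains excluded if all couplings are multiplied by any $\tau\ge1$. On a finite graph, $m_*$ is continuous in $\tau$ and tends to 1 as $\tau\to\infty$. Therefore $m_*^2>1/2$ at $\tau=1$. As $o$ was arbitrary, (\ref{eq:order}) follows.

\paragraph{Order for $n=4$.}
Equation (\ref{eq:order}) also holds for four components. Represent the spins by $SU(2)$ matrices, with $\bS\cdot\bS'=\frac12\mathrm{tr}\,S^\dagger S'$. For two replicas, set $\psi=(S+\ii S')/(1+\ii)$. Then $\mathrm{tr}\,\psi_u^\dagger\psi_v=e_{uv}+\ii j_{uv}$, where now
\[
e_{uv}=\bS_u\cdot\bS_v+\bS'_u\cdot\bS'_v,\quad j_{uv}=\bS_u\cdot\bS'_v-\bS'_u\cdot\bS_v .
\]
Define $\Phi_\alpha$ by the second line of (\ref{eq:Phi}).

Two independent uniform spins can be written as $S=Ue^{\ii b\sigma_3}W^\dagger$ and $S'=Ue^{-\ii b\sigma_3}W^\dagger$. Here $U,W,b$ are independent, $U$ and $W$ are Haar distributed, and $b$ has density proportional to $\sin^22b$ on $[0,\pi/2]$. With $d_\pm=\cos b\pm\sin b$, we have $\psi=U\,\mathrm{diag}(d_+,d_-)W^\dagger$ and
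\[
\mathrm{tr}\,\psi_u^\dagger\psi_v=\sum_{s,s'=\pm}d_{u,s}d_{v,s'}(U_u^\dagger U_v)_{ss'}\overline{(W_u^\dagger W_v)_{ss'}} .
\]
In each term of the expansion of $e^{\Phi_\alpha}$, the $U$ and $W$ integrals are complex conjugates of each other. The moments of $d_\pm$ are nonnegative, since $d_+>0$ and the map $b\to\pi/2-b$ reverses only $d_-$. Thus $\langle\langle e^{\Phi_\alpha-\Phi_0}\rangle\rangle\le1$ for two free replicas.

Now average the second replica at fixed $\bS'_o=\mathbf e$. This replaces $j_{uv}$ by $\mathbf e\cdot(m_v\bS_u-m_u\bS_v)$. We recover (\ref{eq:GD2}) with $\pi_A=1$ for one component of the vector $\sum_ug_u\bS_u/m_u$. Summing over four components gives (\ref{eq:gap}) with 16 in place of 8, and the continuity argument is unchanged.

\paragraph{Joint fluctuations for $n=2$.}
Suppose that $\sum_vK_{uv}\le6K$ at every site, with $K\ge1$. Let $H_1,\dots,H_q$ be disjoint subnetworks, each satisfying the hypothesis of (\ref{eq:order}) with the same $\kappa$. Let $A$ contain one site of each. Additional pins only increase $m_u$, so $m_u\ge1/\sqrt2$ on every $H_i$.

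Given all other angles, the density of one angle relative to the uniform measure is at most $\max_{h\le6K}e^h/I_0(h)\le C\sqrt K$. Hence $\pi_A\le(C\sqrt K)^q$.

Let $g_i$ be sources on $H_i$ with power at most $w_i$. If $|V(g_i)|\ge s_i$, one of the four quantities $\pm\mathrm{Re}\,V(g_i)$, $\pm\mathrm{Im}\,V(g_i)$ is at least $s_i/\sqrt2$. Fix such a choice $X_i$ for each $i$. The Schwarz inequality separates the real from the imaginary parts, and (\ref{eq:GD2}) then gives
\[
\big\langle e^{\sum_i\beta_iX_i}\big\rangle\le\pi_A\,e^{16\sum_i\beta_i^2w_i/\kappa}.
\]
We apply Markov's inequality, optimize the $\beta_i$, and sum over the $4^q$ choices. The result is
\begin{equation}
\Prob\big(|V(g_i)|\ge s_i\ \forall i\big)\le\prod_iC\sqrt K\,e^{-\kappa s_i^2/(128w_i)} .
\label{eq:joint}
\end{equation}

\subsection{Coarse graining}
\label{sec:cg}

We use a hierarchy of cubes with sparse holes, adapted from work on correlated percolation \cite{Sznitman,PRS}. Fix $L$ with $D=R_+(L)<\infty$. Call a block \emph{regular} if $D_B\le D$. In each regular block, choose a \emph{hub} $h_B\in B\cap\cC_B$ by a fixed rule.

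Let $\ell$ be a large integer. A 0-cube is a block, and a $k$-cube consists of $\ell^3$ $(k-1)$-cubes, its \emph{children}. Two children are \emph{separated} if their positions differ by at least 3 in some direction. The \emph{enlargement} of a cube is the union of the $B^+$ over its blocks. Separated children have disjoint enlargements.

\paragraph{Skeletons.}
Consider any marking of the cubes as good or bad such that good blocks are regular, and no good cube has two separated bad children. The \emph{hole} of a good cube is the smallest rectangular box containing its bad children. Its sides are at most 3. The children outside the hole are \emph{kept}.

For a good block, put $H_B=\cC_B$ and $\cE_B=\cE_{\cC_B}$, and let $\mu_B$ be the point mass at $h_B$. For a larger good cube $Q$, we define three objects from its kept children $Q'$. The \emph{skeleton} $H_Q$ is the union of the $H_{Q'}$, the form $\cE_Q$ is the sum of the $\cE_{Q'}$, and the measure $\mu_Q$ is the average of the $\mu_{Q'}$. Note that $\mu_{Q'}\le\ell^3\mu_Q$ and $\cE_Q\le27\cE_{H_Q}$.

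Adjacent good $k$-cubes $Q,\tilde Q$ also carry a \emph{face measure} on $H_Q\cap H_{\tilde Q}$. For $k=0$, it is the point mass at a shared site. For $k\ge1$, it is the average of the face measures of all facing pairs of kept children. There are at least $\ell^2-18\ge\ell^2/2$ such pairs. In particular, adjacent skeletons intersect.

Let $f_Q=\int f\,d\mu_Q$, and let $\nu$ be $\mu_Q$ or a face measure of $Q$. We claim that $\ell$ can be fixed, as a numerical constant, such that every good $k$-cube satisfies
\begin{equation}
\int(f-f_Q)^2\,d\nu\le\gamma_k\,\cE_Q(f),\qquad\gamma_k=32^{-k}D .
\label{eq:poincare}
\end{equation}

For $k=0$, this follows from (\ref{eq:power}). For the induction step, put $F(Q')=f_{Q'}$. Comparing adjacent kept children on their common face measure gives
\[
(F(Q')-F(Q''))^2\le2\gamma_{k-1}(\cE_{Q'}(f)+\cE_{Q''}(f)).
\]
The children that surround the hole form a connected set of bounded size. Extend $F$ into the hole by its value on one of them. The sum $\cE(F)$ of squared differences over the full $\ell\times\ell\times\ell$ grid is then at most $C_1\gamma_{k-1}\cE_Q(f)$, where $C_1$ is independent of $\ell$.

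Let $\bar F$ be the mean of $F$ over the grid. The discrete Poincar\'e inequality gives $\sum(F-\bar F)^2\le\ell^2\cE(F)$. Applying the Schwarz inequality along lines normal to a face bounds the same sum over that face by $4\ell\,\cE(F)$.

The measure $\nu$ is a mixture of child measures. Its weights are at most $2/\ell^3$ in the volume or at most $2/\ell^2$ on a face. The weighted mean of $(F-\bar F)^2$ is therefore at most $8\cE(F)/\ell$, and so is $(\bar F-f_Q)^2$. Writing $f-f_Q=(f-F)+(F-\bar F)+(\bar F-f_Q)$, we find
\[
\int(f-f_Q)^2d\nu\le3\Big(\frac{2}{\ell^2}+\frac{16C_1}{\ell}\Big)\gamma_{k-1}\cE_Q(f).
\]
For large $\ell$, the prefactor is below $1/32$, which proves (\ref{eq:poincare}). This gain of $1/\ell$ is where three dimensions are essential.

By (\ref{eq:poincare}), the means of $f$ on a $k$-cube and on a kept child differ by at most $(\ell^3\gamma_k\cE_Q(f))^{1/2}$. Summing over the levels and using (\ref{eq:power}) shows that
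\begin{equation}
\text{every skeleton has resistance diameter}\le CD .
\label{eq:diam}
\end{equation}

\paragraph{Sparse faults.}
We now fix $\eta=\min\{(16\ell^6)^{-1},\frac12 12^{-125}\}$. Suppose that cubes can have random \emph{faults}, and that every irregular block has one. Suppose also that, for any $k_i$-cubes $Q_i$ with disjoint enlargements,
\begin{equation}
\Prob(\text{all }Q_i\text{ have faults})\le\prod_i2\eta\,2^{-k_i} .
\label{eq:faults}
\end{equation}
Mark a cube as bad if it has a fault or two separated bad children.

A bad cube is the root of a binary tree whose leaves have faults and disjoint enlargements. Summing (\ref{eq:faults}) over these trees bounds the probability that a $k$-cube is bad by $b_k$, where
\[
b_0=2\eta,\qquad b_k=2\eta\,2^{-k}+\ell^6b_{k-1}^2 .
\]
By induction, $b_k\le4\eta\,2^{-k}$.

A block is reached from $Q$ through kept children if $Q$ is good and none of the block's ancestors up to $Q$ has a bad child. This fails with probability at most $\ell^3\sum_kb_k\le8\ell^3\eta<0.1$. Hence, for any two blocks $B,B'$ of $Q$,
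\begin{equation}
\Prob(Q\text{ is good and both are reached})\ge0.8 .
\label{eq:reach}
\end{equation}

\section{Results}
\label{sec:results}

Our main result is the following.

\smallskip
\noindent\emph{For every $n\ge2$, every dilution $p$, and all block sizes $L$ and $L'$,}
\begin{equation}
\boxed{\ \frac{c\,J}{R_+(L)\ln2L}\le T_c(p)\le\frac{C\,J}{R_-(L')}\ }
\label{eq:main}
\end{equation}
\emph{with constants that depend only on $n$. For $n=2$ and $n=4$, the factor $\ln2L$ can be omitted, and $D_B$ can be replaced by the resistance diameter of the completed cluster $\cC_B$.}

\subsection{Upper bound}
\label{sec:upper}

This part adapts the argument of Chayes \cite{Chayes}, also used by Li \cite{Li}, to random shells. The embedded XY model has couplings at most $K$. Therefore $\langle\bS_u\cdot\bS_v\rangle$ is at most $n/2$ times its value for $n=2$, and it suffices to treat the XY model.

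Write $\bS_u=(a_u\sigma_u,\bar a_u\tau_u)$ with signs $\sigma_u,\tau_u$ and amplitudes $a_u=|\cos\theta_u|$, $\bar a_u=|\sin\theta_u|$. At fixed amplitudes, the signs form two independent Ising models with couplings $Ka_ua_v$ and $K\bar a_u\bar a_v$. Introduce the Fortuin--Kasteleyn (FK) clusters of $\sigma$. Then $\langle\bS_u\cdot\bS_v\rangle$ is at most twice the probability that $u$ and $v$ are FK-connected.

Take blocks $B_i$ of side $L'$ with disjoint $B_i^+$. Let $\mathcal I$ be the set of sites strictly between the two terminals of their shells. We compare with the system $(+)$ in which all spins outside $\mathcal I$ are pinned to $\theta=0$.

At fixed amplitudes, the probability that FK paths cross all shells increases if the sites outside $\mathcal I$ are wired together and given $a_u=1$ \cite{Grimmett}. The resulting bound is an increasing function of the amplitudes in $\mathcal I$.

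The density of the amplitudes is the product of the two Ising partition functions and of single-site factors. Griffiths' inequalities give two properties. First, in the $(+)$ system the logarithm of this density has nonnegative mixed derivatives. Second, for any fixed amplitudes outside $\mathcal I$, the ratio of the true density to the $(+)$ density decreases in each $a_u$. Indeed, pinning strengthens the $\sigma$ correlations and weakens the $\tau$ correlations. By the FKG inequality \cite{FKG}, the probability of crossing all shells is thus at most its value in the $(+)$ system, where the shells are independent.

For one pinned shell, the probability of no crossing is $Z^{+-}/Z^{++}$, the ratio of the partition functions with opposite and equal terminal spins. Let $f$ be the potential for unit voltage across the shell, so that $\cE(f)=1/R_B$. Shift $\theta\to\theta+\pi f$ and apply Jensen's inequality. The terms odd in $\theta$ average to zero, leaving
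\begin{equation}
Z^{+-}/Z^{++}\ge\exp(-\pi^2K/2R_B).
\end{equation}
If $K<2\eta R_-(L')/\pi^2$, the disorder-averaged crossing probability is therefore at most $2\eta$ per shell.

An FK path that reaches distance $d$ in the maximum norm visits a self-avoiding chain of $j=\lfloor d/L'\rfloor-3$ blocks and crosses all their shells. There are at most $6^j$ such chains. Each contains at least $j/125$ blocks with disjoint $B^+$. The averaged connection probability is thus at most $6^j(2\eta)^{j/125}\le2^{-j}$. This proves the upper bound in (\ref{eq:main}).

\subsection{Lower bound for $n=2$ and $n=4$}
\label{sec:lower24}

Let the only faults be the irregular blocks. Then (\ref{eq:faults}) holds by independence. For $K\ge CD$, Eqs.~(\ref{eq:diam}) and (\ref{eq:order}) give correlations of at least $1/\sqrt2$ throughout any skeleton. Let $\chi_B$ be the indicator that $B$ is regular. By (\ref{eq:reach}), any two blocks of a cube $Q$ satisfy
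\begin{equation}
[\chi_B\chi_{B'}\langle\bS_{h_B}\cdot\bS_{h_{B'}}\rangle]\ge1/2 .
\label{eq:hubs}
\end{equation}
Choose the largest $Q$ whose enlargement fits into the sample. It contains at least $N/(2\ell L)^3$ blocks. All other correlations are nonnegative, so
\begin{equation}
[\langle|\mathbf m|^2\rangle]\ge\tfrac12(2\ell L)^{-6}
\end{equation}
for all large $N$, and the system is ordered. Only the resistance diameter of the completed clusters has been used.

\subsection{Lower bound for Heisenberg spins and general $n$}
\label{sec:lowern}

We have no analog of (\ref{eq:GD}) for $n=3$, so we work with the embedded XY models. Their couplings are strong wherever the projections $r_u$ are not small. Spins that are roughly aligned have large projections on enough planes to determine their directions. The XY estimates for those planes then show that the alignment is in fact much better. We repeat this improvement from scale to scale.

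Fix
\begin{equation}
\rho=\frac1{8n},\qquad\Delta=\frac\rho{\ell^3},\qquad\delta=\frac{\rho^2\Delta}{4\sqrt n} .
\end{equation}
The \emph{spread} of a set of spins is the largest Euclidean distance between two of them. A coordinate plane is \emph{visible} for the set if $r\ge\rho$ for all its members.

\paragraph{From angles to spins.}
\emph{Let $X$ be the union of two sets of spins, each of spread at most $\rho$. If, in every visible plane, all angles agree within $4\delta$, then $X$ has spread at most $\Delta$.}

Each of the two sets has a coordinate whose modulus is at least $1/\sqrt n-\rho\ge1/(2\sqrt n)$ throughout that set. Let this be $S^1$ for the first set. A coordinate plane containing both axes has $r\ge1/(2\sqrt n)$ on $X$ and is visible.

In this plane, $S^1/r$ varies by at most $4\delta\le1/(4\sqrt n)$ over $X$. So $S^1$ has one sign on $X$, and $|S^1|\ge1/(8n)=\rho$. All planes $(1,a)$ are therefore visible, and each ratio $S^a/S^1$ varies by at most $4\delta/\rho^2$. The map $\mathbf x\mapsto(1,\mathbf x)/|(1,\mathbf x)|$ does not increase distances. The spread is thus at most $4\sqrt n\,\delta/\rho^2=\Delta$.

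\paragraph{Thermal faults.}
Each coordinate plane $P$ defines its own marking. A block is $P$-good if it is regular and $P$ is visible for $\cC_B$. A larger cube is $P$-good unless it has two separated $P$-bad children. This marking depends only on the dilution and on the components frozen in the embedding. With its measures, define $M_Q=\int e^{\ii\theta}d\mu_Q$.

In addition to irregular blocks, we now admit two kinds of faults.
\begin{itemize}
\item[(i)] A regular block has a fault if, for some cluster formed during its optimal assembly, two angles in a plane visible for that cluster differ by more than $\delta$.
\item[(ii)] A $k$-cube $Q$ with $k\ge1$ has a fault if, for some $P$, it is $P$-good and has a $P$-kept child $Q'$ such that
\begin{equation}
|M_Q-\lambda M_{Q'}|>\delta\,4^{-k}\quad\text{for all }\lambda\ge1/\sqrt2 .
\label{eq:fault2}
\end{equation}
\end{itemize}
From now on, ``good'', ``kept'' and ``skeleton'' without the prefix $P$ refer to the marking that these faults generate as in Sec.~\ref{sec:cg}.

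\paragraph{Good cubes are aligned.}
\emph{The spins on the skeleton of a good cube have spread at most $\Delta$.}

For a block, we follow the assembly. Each new cluster is the union of at most two earlier ones, which have spread at most $\Delta\le\rho$ by induction. There is no fault of type (i), so its angles agree within $\delta$ in all visible planes. Its spread is therefore at most $\Delta$ as well.

Now let $Q$ be a good $k$-cube, and assume the statement for its kept children. These form a connected set, and adjacent skeletons intersect. The spread on $H_Q$ is thus at most $\ell^3\Delta=\rho$.

Let $P$ be visible for $H_Q$. All blocks reached from $Q$ are $P$-good. Proceed upward through the cubes reached from $Q$. If the kept children of such a cube are $P$-good, its $P$-bad children lie in its hole. The cube is then $P$-good, and its $P$-hole lies inside its hole. Consequently all these cubes are $P$-good, and their kept children are $P$-kept.

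Consider a chain $B=Q_0\subset Q_1\subset\dots\subset Q_k=Q$ of kept children. There are no faults of type (ii), so
\[
|M_{Q_j}-\lambda_jM_{Q_{j-1}}|\le\delta\,4^{-j}\quad\text{for some }\lambda_j\ge1/\sqrt2 .
\]
Starting from $|M_B|=1$, induction gives $|M_{Q_j}|\ge2^{-j}$. The phase changes at step $j$ by at most $\arcsin(\delta2^{-j}/\sqrt2)\le\delta2^{-j}$. The angle of $h_B$ is thus within $\delta$ of $\arg M_Q$, and every angle on $\cC_B$ is within $2\delta$ of it.

All angles on $H_Q$ therefore agree within $4\delta$ in every visible plane. The spread is at most $\Delta$, which completes the induction.

\paragraph{Faults are rare.}
We verify (\ref{eq:faults}) for $K\ge CD\ln2L$. Fix the dilution, and take cubes $Q_i$ with disjoint enlargements. For each, specify a \emph{witness} of a thermal fault. For type (i), this is a plane, a stage of the assembly and a pair of sites. For type (ii), it is a plane and a child. There are at most $CL^9$ witnesses per cube.

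First consider the witnesses that share a plane $P$, and freeze the other components. This determines the subnetworks $H_i$, which are assembly clusters or $P$-skeletons. It also determines whether the visibility and marking conditions of the faults hold. If they do, the $H_i$ are disjoint, with couplings at least $\kappa=\rho^2K$ and resistance diameters at most $CD$. Thus (\ref{eq:joint}) applies.

For type (i), put a unit source and a unit sink on the two sites. The power is at most $D$. Projection onto the unit disk does not increase distances, and $1/m_u\ge1$. The fault therefore implies $|V|\ge|e^{\ii\theta_u}-e^{\ii\theta_v}|\ge\delta/2$.

For type (ii), let $m_Q=\int m\,d\mu_Q$, which lies in $[1/\sqrt2,1]$. Choose
\begin{equation}
g_u=m_u\Big(\frac{\mu_Q(u)}{m_Q}-\frac{\mu_{Q'}(u)}{m_{Q'}}\Big).
\end{equation}
These sources sum to zero and obey $|g|\le\sqrt2\,\ell^3\mu_Q$. By (\ref{eq:power}) and (\ref{eq:poincare}), their power is at most $54\ell^632^{-k}D$. Moreover, $V(g)=M_Q/m_Q-M_{Q'}/m_{Q'}$. Taking $\lambda=m_Q/m_{Q'}$ in (\ref{eq:fault2}) shows that the fault implies $|V|>\delta4^{-k}$.

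In both cases, $s_i^2/w_i\ge c\,2^{k_i}/D$. The resulting bound (\ref{eq:joint}) is uniform in the frozen components and survives averaging over them.

There are $n(n-1)/2$ planes. The probability that all witnesses occur is at most the smallest of the single-plane bounds, and hence at most their geometric mean. Summing over witnesses, we find that all $Q_i$ have thermal faults with probability at most
\begin{equation}
\prod_iCL^9\Big(\sqrt K\,e^{-c\,2^{k_i}K/D}\Big)^{2/(n(n-1))} .
\label{eq:thermal}
\end{equation}
Since $D\le27L^3$, we have $\sqrt K\le CL^{3/2}\sqrt{K/D}$. Each factor in (\ref{eq:thermal}) is therefore below $\eta\,2^{-k_i}$ once $K/D$ exceeds a large multiple of $\ln2L$.

This holds for every realization of the dilution. Blocks with disjoint enlargements are irregular independently, each with probability at most $\eta$. Summing over which blocks are irregular gives (\ref{eq:faults}).

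\paragraph{Long-range order.}
Equation (\ref{eq:reach}) now holds for the joint distribution of vacancies and spins. With probability at least $0.8$, two given blocks of $Q$ are regular and their hub spins have a scalar product of at least $1-\Delta^2/2\ge0.9$. The left side of (\ref{eq:hubs}) is thus at least $0.8\times0.9-0.2>1/2$. Order follows as in Sec.~\ref{sec:lower24}, and the proof of (\ref{eq:main}) is complete.

\subsection{Crossover exponent}
\label{sec:exponent}

We first note two consequences that need no scaling assumption. For $p<p_c$, the following holds with probability tending to one as $L\to\infty$: a block $B$ is spanned, and $B^+$ contains only one cluster of diameter at least $L-1$ \cite{PP}. So $R_+(L)$ is finite for large $L$, and the lower bound in (\ref{eq:main}) is positive at every $p<p_c$.

Furthermore, the ordering temperatures for two values of $n$ differ by at most a constant times $R_+(L)\ln(2L)/R_-(L')$. A dependence of $\phi$ on the spin symmetry would thus require the resistor network itself to have two different resistance scales.

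Now assume (\ref{eq:scaling}). Inserting it into (\ref{eq:main}) gives
\begin{equation}
T_c=J\,|p-p_c|^{\phi+o(1)},\qquad\phi=\nu_p\tilde\zeta_R ,
\label{eq:phi}
\end{equation}
for every $n\ge2$. Suppose in addition that (\ref{eq:scaling}) holds with constant factors in place of $\xi_p^{o(1)}$. Then $T_c\,\xi_p^{\tilde\zeta_R}/J$ stays between two positive constants for $n=2$ and $n=4$. For other $n$, it can fall below a constant by at most a factor of order $\ln\xi_p$.

The estimates $\nu_p=0.876(2)$ and $\tilde\zeta_R=1.28(2)$ quoted in Ref.~\cite{KLV} yield $\phi=1.12(2)$. This is compatible with the three Monte Carlo values reported there.

\subsection{Hexagonal ferrite lattice}
\label{sec:hexa}

The derivation of (\ref{eq:main}) uses little about the lattice. For the hexaferrite model, let a block consist of $L^3$ double unit cells, and let faces be outer layers of cells. We keep unit resistors on all bonds.

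The lower bound uses only the smallest coupling, the largest sum of couplings at a site, and the number of sites per cell. The upper bound uses the largest coupling. Since bonds may join cells that touch along an edge or at a corner, the chains in Sec.~\ref{sec:upper} have 26 possible steps instead of 6, which changes $\eta$.

Equation (\ref{eq:main}) therefore holds for the ferrimagnetic order parameter, with lattice-dependent constants. If the resistor network obeys (\ref{eq:scaling}) with the universal three-dimensional exponents, (\ref{eq:phi}) follows again. An asymptotic exponent of $2/3$ is then excluded for this model. The weak frustrating interactions of the real material are not covered.

\section{Conclusion}
\label{sec:concl}

We have studied the phase boundary of three-dimensional diluted magnets with continuous symmetry by analytical means, with two main results.

First, $T_c$ lies between two inverse resistances of finite blocks, up to constants and, for $n\ne2,4$, one logarithm. This holds at all dilutions and for all $n\ge2$. It accounts for vortices and spin-wave interactions without approximation.

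Second, the relation $\phi=\nu_p\tilde\zeta_R$ and the super-universality suggested by the simulations \cite{KLV} follow from resistance scaling alone. No assumption about the magnetic fluctuations remains.

The second result is conditional, because we have not proved (\ref{eq:scaling}). That assumption includes the statement that partly assembled clusters have the same resistance exponent as bulk clusters. A resistance exponent has recently been shown to exist for planar critical percolation \cite{DMMY}, and a three-dimensional counterpart is the natural next step. It is also open whether the logarithm can be removed for Heisenberg spins, as the case $n=4$ suggests. Finally, our constants are far from optimal, so the bounds do not determine the width of the critical region or the preasymptotic exponents seen in the simulations.

\end{document}
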